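\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\pagestyle{plain}

\title{Exponential equations that are rotund at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
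Zilber's quasiminimality conjecture would follow from his Exponential-Algebraic Closedness conjecture, which predicts when a variety $V\subseteq\C^n\times(\C^\times)^n$ contains a point $(z,e^z)$. We prove this prediction, with Zariski dense solutions, whenever $V$ stays rotund after its additive projection is replaced by its asymptotic cone. In particular, it holds for $Z\times W$ when $Z$ is any homogeneous variety and $W$ is any subvariety of the torus. The proof uses vanishing theorems for perverse sheaves and a rescaling argument.
\end{abstract}

\maketitle

\section{Introduction}

Zilber's quasiminimality conjecture \cite{Zil97} predicts that every subset of $\C$ definable from polynomials and $\exp$ is countable or cocountable. Dembner \cite{Dem26} recently proved that this fails for some other entire functions of one variable, and Frank \cite{Fra26} has studied an explicit function of two variables for which it fails. In both cases the cause is a family of systems of equations that is solvable for an open set of parameters and unsolvable for uncountably many others. To rule this out for $\exp$, one would like to know that exponential equations have the solutions predicted by counting dimensions.

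Write $T_n=(\C^\times)^n$. Varieties are irreducible, and \emph{very general} means outside a countable union of proper subvarieties. Given a closed variety $V\subseteq\C^n\times T_n$, let $Z$ be the closure of its projection to $\C^n$, and let $V_z\subseteq T_n$ be the fibre over $z$. An integer matrix $M$ with $n$ columns acts by $(z,w)\mapsto(Mz,w^M)$. We call $V$ \emph{rotund} if its image under every $M$ has dimension at least $\rk M$. It is \emph{additively free} if $Z$ lies in no translate of a proper rational subspace, and \emph{free} if also its projection to $T_n$ lies in no translate of a proper subtorus.

\begin{conjecture}[Exponential-Algebraic Closedness, \cite{Zil05}]\label{conj:EAC}
Every free and rotund variety $V\subseteq\C^n\times T_n$ contains a point $(z,e^z)$.
\end{conjecture}

Bays and Kirby \cite{BK18} showed that Conjecture~\ref{conj:EAC} implies quasiminimality. It was proved for $Z=\C^n$ by Brownawell and Masser \cite{BM17} (see also \cite{DFT21,AKM23}), for $Z$ a curve by Mantova and Masser \cite{MM24}, and for $V=L\times W$ with $L$ linear by Gallinaro \cite{Gal23}; a survey is given in \cite{AG24}. We will allow $Z$ to have any dimension and any degree, and ask only that rotundity be visible at infinity.

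The \emph{asymptotic cone} $Z_\infty$ is the set of limits of $z_j/R_j$, where $z_j\in Z$ and $R_j\to\infty$. It is an algebraic cone of pure dimension $d=\dim Z$.

\begin{definition}
A closed variety $V\subseteq\C^n\times T_n$ of dimension $n$ is \emph{rotund at infinity} if some irreducible component $Y$ of $Z_\infty$ satisfies
\begin{equation}\label{eq:rotund}
\dim MY+\dim V_z^M\geq\rk M
\end{equation}
for all integer matrices $M$ and very general $z\in Z$.
\end{definition}

\begin{theorem}\label{thm:main}
If $V$ is additively free and rotund at infinity, then the points $(z,e^z)$ of $V$ are Zariski dense in $V$.
\end{theorem}

The cone $Y$ need not be additively free, and neither $Y$ nor $V_z$ need be in general position with respect to the matrices $M$. When $Z$ is homogeneous we have $Z_\infty=Z$, which gives the following.

\begin{corollary}\label{cor:cones}
Let $Z\subseteq\C^n$ be homogeneous and let $W\subseteq T_n$ have dimension $n-\dim Z$. If $Z\times W$ is additively free and rotund, then its points $(z,e^z)$ are Zariski dense. The same holds if $W=V_z$ varies algebraically with $z$, provided its very general member is rotund together with $Z$.
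\end{corollary}

For example, taking $Z$ to be a Veronese cone, the solutions of
\[
e^{x^2}+e^{xy}=1,\qquad e^{y^2}+e^{yz}=1,\qquad e^{z^2}+e^{zx}=1
\]
are Zariski dense in $\C^3$. Since the fibre may vary, Theorem~\ref{thm:main} also allows algebraic coefficients and many nested exponentials. It contains the case $Z=\C^n$ and, after dividing by the stabilizer of $V_z$, the case of curves. It contains Gallinaro's theorem too, but we use that theorem in the proof. If the very general member of a one-parameter family satisfies our hypotheses, then the solvable parameters are cocountable, so the behaviour found by Dembner cannot occur there.

We do not prove Conjecture~\ref{conj:EAC} in full, and we do not prove quasiminimality. Our hypothesis can fail because different equations involve exponents of different growth rates, as in $e^x+e^y=e^{x^2}+e^{y^2}=1$. It can also fail because of nesting, as in $\exp(e^t)+\exp(e^{it})=1$.

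The first step is the Rabinowitsch trick, used in this setting in \cite{BM17}.

\begin{proposition}\label{prop:one}
To prove Theorem~\ref{thm:main}, it suffices to find one point $(z,e^z)$ on every $V$ satisfying its hypotheses.
\end{proposition}

\begin{proof}
Let $h$ be a nonzero regular function on $V$. Adjoin coordinates $(z_0,w_0)\in\C\times\C^\times$ subject only to $w_0=h(z,w)$. A solution on the new variety gives one on $V$ with $h\neq0$. The new additive projection $Z\times\C$ is additively free, and we claim that $Y\times\C$ satisfies \eqref{eq:rotund}. This is clear for matrices not involving the new coordinate. Otherwise, row operations let us assume that exactly one row involves it. That row adds one to the rank and one to the dimension of the image of $Y\times\C$, so the inequality follows from the one for the other rows.
\end{proof}

We look for solutions with $z=Ry+o(R)$, where $y\in Y$ and $R$ is large. Taking absolute values in $e^z\in V_z$ suggests that $\re y$ should lie in the tropical variety of $V_z$. This is a real condition, and it is not clear that any general point of $Y$ satisfies it. In Section~\ref{sec:real} we prove that some do, by counting the cohomological dimensions of slabs. Such a point gives approximate solutions with error $o(R)$. In Section~\ref{sec:limits} we minimize the error and show that it becomes bounded, since otherwise a limit of the equation would tell us how to reduce it. The limiting equation has linear exponents and polynomial coefficients. A second limit makes the coefficients constant, and then Gallinaro's theorem applies.

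\section{Real parts and tropical varieties}\label{sec:real}

Let $n=d+m$ with $d\geq1$. We write $\Log w=(\log|w_1|,\dots,\log|w_n|)$, and identify the tangent spaces of $T_n$ with $\C^n$ using $d\log$. Let $W\subseteq T_n$ be a closed variety of dimension $m$. Its tropicalization $\Trop W$ is the set of limits of $\Log(w_j)/R_j$, where $w_j\in W$ and $R_j\to\infty$. This is the support of a rational fan of pure dimension $m$ \cite{MS15}, whose closed maximal cones we call \emph{facets}. A subspace $L\subseteq\C^n$ of dimension $d$ is \emph{transverse} to a facet $\sigma$ if $L\oplus\C\sigma=\C^n$. It is transverse to $W$ if $L\oplus T_wW=\C^n$ for general $w\in W$.

We also use the description of $\Trop W$ from \cite{HKT09}. Let $W^\circ\subseteq W$ be a smooth dense open subset, and let $\overline W$ be a smooth projective compactification whose boundary $\bigcup_\rho D_\rho$ has simple normal crossings. Let $v_\rho\in\Z^n$ list the pole orders of $w_1,\dots,w_n$ along $D_\rho$. Whenever some of the $D_\rho$ have a common point, the cone spanned by their vectors $v_\rho$ lies in $\Trop W$.

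\begin{lemma}\label{lem:transverse}
For $L$ of dimension $d$, the following are equivalent.
\begin{enumerate}
\item $\dim ML+\dim W^M\geq\rk M$ for all integer matrices $M$.
\item $L$ is transverse to $W$.
\item $L$ is transverse to a facet of $\Trop W$.
\end{enumerate}
In this case, for any $W^\circ$ and $\overline W$, there are $m$ divisors $D_\rho$ with a common point whose vectors span a complement to $L$.
\end{lemma}

\begin{proof}
Kirby \cite[Proposition~6.2 and Remark~6.3]{Kir19} deduced from Ax's theorem that on a rotund variety, the map $(z,w)\mapsto we^{-z}$ is open on a dense Zariski open subset. Applied to $L\times W$, this shows that (1) implies (2).

Assume (2), and let $\eta$ be the invariant $m$-form on $T_n$ obtained from a volume form on $\C^n/L$. It restricts to a nonzero logarithmic form on $\overline W$, so its class in $H^m(W^\circ,\C)$ is nonzero \cite{Del71}. This class comes from $H^m(T_n)$, which is pure of weight $2m$. By strictness its image in $\mathrm{Gr}^W_{2m}H^m(W^\circ)$ is nonzero, so $\eta$ has nonzero residue at a point where $m$ divisors meet. That residue is $\pm\eta(v_{\rho_1},\dots,v_{\rho_m})$. This proves the last assertion, and hence (3).

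Finally, (3) implies (1) because $\dim W^M\geq\dim M\sigma$ for every facet $\sigma$.
\end{proof}

The main result of this section is the following. It is in the spirit of the higher convexity of amoeba complements \cite{Hen04}; for linear $Y$, compare \cite{Gal23}.

\begin{theorem}\label{thm:real}
Let $Y\subseteq\C^n$ be a variety of dimension $d$ whose general tangent space is transverse to $W$. Outside any countable union of proper subvarieties of $Y$, there is a smooth point $y$ such that $\re y$ lies in a facet of $\Trop W$ transverse to $T_yY$.
\end{theorem}

For a continuous function $f\colon X\to\R$, let $e(f)$ be the supremum of the integers $j$ such that
\[
H^j_c\bigl(f^{-1}[a,b),\C\bigr)\neq0\quad\text{for some }a<b.
\]
We only use functions for which $Rf_!\C$ is constructible with respect to a finite partition of $\R$ into points and intervals. A half-open interval has no compactly supported cohomology, so $e(f)$ only detects the jumps of $Rf_!\C$. We need three estimates.

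\begin{lemma}\label{lem:sum}
The function $f(x)+g(y)$ on a product satisfies $e(f+g)\leq e(f)+e(g)$.
\end{lemma}

\begin{proof}
Let $\mathcal F=Rf_!\C$ and $\mathcal G=Rg_!\C$. We must bound the cohomology of $\mathcal F\boxtimes\mathcal G$ on $\{a\leq s+t<b\}$. Cut $\R$ into intervals $(-\infty,c_1),[c_1,c_2),\dots,[c_N,\infty)$ on whose interiors $\mathcal F$ is constant. On the interval starting at $c_i$, the complex $\mathcal F$ maps to the direct image of its restriction to the interior, which is constant. The fibre of this map is supported at $c_i$, with stalk $\mu_i=R\Gamma_c([c_i,c_i+\eps),\mathcal F)$ in degrees at most $e(f)$.

The constant pieces contribute nothing, since each of our intervals meets $[a-t,b-t)$ in a half-open interval or not at all. The piece at $c_i$ contributes $\mu_i\otimes R\Gamma_c([a-c_i,b-c_i),\mathcal G)$.
\end{proof}

We will twice use the fact that if $X$ is an algebraic variety and the fibres of a morphism $\pi$ on $X$ have dimension at most $f$, then $R\pi_!\C$ lies in perverse degrees at most $\dim X+f$. Indeed, $R^j\pi_!\C$ vanishes for $j>2f$, and otherwise its support has dimension at most $\dim X-j/2$.

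\begin{lemma}\label{lem:additive}
Let $X$ be a quasi-projective variety of dimension $d$, and let $\pi\colon X\to\C^k$ have fibres of dimension at most $f$. For each integer $i$, the nonzero linear forms $\ell$ with
\[
e(\re\,\ell\circ\pi)\geq d+f+i
\]
lie in an algebraic cone of dimension at most $k-i$.
\end{lemma}

\begin{proof}
We may assume $i\geq1$. The complex $K=R\pi_!\C[d+f]$, extended by zero to $\PP^k$, lies in perverse degrees at most $0$. Let $\mathcal R$ be its Radon transform, the complex on the dual projective space whose stalk at a hyperplane $H$ is $R\Gamma(H,K)$. Brylinski's theorem (\cite[\S5]{Bry86}, \cite[Chapter~IV]{KW01}) says that the Radon transform of a perverse sheaf has constant perverse cohomology in all degrees other than $k-1$. So, modulo constant sheaves, we can replace $\mathcal R$ by its perverse truncation $\mathcal R'$ in degrees at most $k-1$. The closed support $S_j$ of $\mathcal H^j(\mathcal R')$ has dimension at most $k-1-j$.

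The hyperplanes $\{\ell=c\}$, for $c\in\C$, form a line $\Lambda_\ell$, and $R\ell_!K=\mathcal R|_{\Lambda_\ell}$. These lines are the fibres of a projection to $\PP^{k-1}$. On a strip $\{a\leq\re c<b\}$, a constant sheaf has no compactly supported cohomology. A constructible sheaf has none in degrees at least $2$, and none in degree $1$ if its support is finite. So cohomology in degree at least $i$ can occur only if $\Lambda_\ell$ meets some $S_j$ with $j\geq i$, or lies in $S_{i-1}$. Either condition confines $[\ell]\in\PP^{k-1}$ to dimension at most $k-1-i$.
\end{proof}

For the third estimate, fix $W^\circ$ and $\overline W$. Choose sections $s_\rho$ cutting out the $D_\rho$, and Hermitian metrics on their line bundles. Take $\eps>0$ so small that at each $w\in W^\circ$, the divisors with $\|s_\rho(w)\|\leq\eps$ have a common point and the corresponding differentials $d\log\|s_\rho\|$ are independent. Define
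\[
t_\rho=\max\bigl(0,\log\eps-\log\|s_\rho\|\bigr),\qquad \tau=\sum_\rho t_\rho v_\rho .
\]
Then $\tau$ maps $W^\circ$ into $\Trop W$, and $\tau-\Log$ is bounded. For nonzero $\ell\in\R^n$, let
\[
Q_\ell=\{q\in\R^n: q\cdot v_\rho=0\text{ whenever }\ell\cdot v_\rho=0\}.
\]
This is a rational subspace containing $\ell$, and only finitely many such subspaces occur. For each, fix a matrix $M_\ell$ whose rows are a basis of $Q_\ell\cap\Z^n$.

\begin{lemma}\label{lem:multiplicative}
If the fibres of $w\mapsto w^{M_\ell}$ on $W^\circ$ have dimension at most $f$, then $e(-\ell\cdot\tau)\leq m+f$.
\end{lemma}

\begin{proof}
The map $t=(t_\rho)$ to the closed orthant is proper. By Ehresmann's theorem for manifolds with corners, it is a fibre bundle over each open face. So $Rt_!\C$ is locally constant on faces, and is therefore invariant under positive rescaling of each coordinate. Writing $g=-\ell\cdot\tau$, it follows that $Rg_!\C$ jumps only at $0$, and that $e(g)$ depends only on the signs of the numbers $\ell\cdot v_\rho$. We may thus replace $\ell$ by any nonzero integer vector $q$ in a certain open cone of $Q_\ell$.

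Let $\chi(w)=w^q$ and $g'=-\log|\chi|$. Since $g-g'$ is bounded, the closed sets $\{g\geq c\}$ and $\{g'\geq c\}$ are interleaved. Their compactly supported cohomology is independent of $c$ for $c\gg0$, and for $c\ll0$. Hence $g$ and $g'$ have the same cohomology over $[-c,c)$ for large $c$. So $e(g)$ is the top degree of $H^*_c(\mathcal A,R\chi_!\C)$, where $\mathcal A\subseteq\C^\times$ is a large half-open annulus.

Let $P$ be a perverse sheaf on $\C^\times$ and $\mathcal L$ a general local system of rank one. Both $H^*_c(\mathcal A,P)$ and $H^*_c(\C^\times,P\otimes\mathcal L)$ are concentrated in degree zero, with dimension the Euler characteristic of $P$. Applying this to the perverse cohomology of $R\chi_!\C$, we find that $e(g)$ is the top degree of $H^*_c(W^\circ,\chi^*\mathcal L)$.

Now let $\pi(w)=w^{M_\ell}$. The generic vanishing theorem \cite{GL96,LMW18} says that a perverse sheaf on a torus, twisted by a rank one local system from a dense Zariski open set, has compactly supported cohomology only in degree zero. Since $R\pi_!\C$ lies in perverse degrees at most $m+f$, we get $H^j_c(W^\circ,\pi^*\mathcal L')=0$ for $j>m+f$ and general $\mathcal L'$. Each admissible $q$ gives a one-parameter group of such local systems, and the union of these groups is Zariski dense. Choose $q$ so that its group meets the open set of general $\mathcal L'$.
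\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
The points $y$ in the statement form a semialgebraic set, hence a finite union of connected real analytic manifolds. By Baire's theorem, it suffices to show that this set is Zariski dense. Suppose instead that it misses a dense open subset $Y^\circ\subseteq Y$.

\emph{Step 1: choices.} For each facet $\sigma$, let $p_\sigma\colon\C^n\to\C^n/\C\sigma\cong\C^d$ be the quotient map, written in real coordinates. Call $\sigma$ \emph{good} if $p_\sigma|_Y$ is dominant, and otherwise let $H_\sigma\neq\C^d$ be the closure of $p_\sigma(Y)$. Good facets exist by Lemma~\ref{lem:transverse}. Shrink $Y^\circ$ so that it is smooth and $p_\sigma$ is \'etale on it for each good $\sigma$. Our assumption says that $\re Y^\circ$ meets no good facet.

Pick $y_0\in Y^\circ$ and let $L=T_{y_0}Y$. Let $W^\circ$ be the set of smooth points of $W$ with $L\oplus T_wW=\C^n$. Construct $\tau$ as above, and define
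\[
\Phi\colon Y^\circ\times W^\circ\to\R^n,\qquad \Phi(y,w)=\re y-\tau(w).
\]
By Lemma~\ref{lem:transverse}, there is an open set $U\subseteq W^\circ$ on which $\tau$ is a submersion to a real $m$-plane whose complexification is complementary to $L$. So $\Phi$ is a submersion near $(y_0,w_0)$ for $w_0\in U$. For $x$ near $\Phi(y_0,w_0)$, the points $y$ near $y_0$ with $\re y-x\in\tau(U)$ form a totally real $d$-manifold, which is Zariski dense in $Y$.

Choose such an $x\neq0$ so that, whenever $\sigma$ is not good, $p_\sigma x$ is not tangent to $H_\sigma$ at a general point. This excludes finitely many proper subspaces. Put $x_0=2x$, and shrink $Y^\circ$ to arrange the following.
\begin{enumerate}
\item If $\sigma$ is not good, then $p_\sigma(Y^\circ)$ consists of smooth points of $H_\sigma$ at which $p_\sigma x_0$ is not tangent. It also avoids $H_\sigma^*=\{-\bar h:h\in H_\sigma\}$, unless $H_\sigma^*=H_\sigma$.
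\item For each of the finitely many matrices $M=M_\ell$, the fibres of $M$ on $Y^\circ$ have dimension $d-\dim MY$.
\end{enumerate}
By the Zariski density just noted, $\Phi$ is still a submersion at some point over $x_0/2$.

\emph{Step 2: a nonzero class.} Let $C$ and $C_0$ be the preimages under $\Phi$ of the segments $(0,1)x_0$ and $[0,1)x_0$. We claim that $C$ is closed in $C_0$. Otherwise there are points $(y_j,w_j)\to(y,w)$ with $\Phi(y_j,w_j)=s_jx_0$ and $s_j\downarrow0$. We may assume that all $\tau(w_j)$ lie in one facet $\sigma$. Then $\re y\in\sigma$, so $\sigma$ is not good. The points $h_j=p_\sigma y_j$ satisfy $\re h_j=s_jp_\sigma x_0$, and their limit $h=p_\sigma y$ is purely imaginary. Thus $h\in H_\sigma^*$, and (1) gives $H_\sigma^*=H_\sigma$. But now $h_j$ and $-\bar h_j$ are points of $H_\sigma$ tending to $h$, with difference $2s_jp_\sigma x_0$. So $p_\sigma x_0$ is tangent at $h$, contrary to (1).

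The Thom class of the open segment in $\R^n\setminus\{0,x_0\}$ pulls back to a class of degree $n-1$ with support in $C$. This class is nonzero, as we see by restricting it to a neighbourhood where $\Phi$ is a submersion. By duality on an oriented $2n$-manifold, $H^{n+1}_c(C)\neq0$. Since $C$ is open and closed in $C_0$, we conclude that
\begin{equation}\label{eq:nonzero}
H^{n+1}_c(C_0)\neq0.
\end{equation}

\emph{Step 3: the same group vanishes.} Let $E=\{\ell\in\R^n:\ell\cdot x_0=1\}$, and consider
\[
I=\{(p,\ell)\in(Y^\circ\times W^\circ)\times E:0\leq\ell\cdot\Phi(p)<1\}.
\]
If $\Phi(p)\notin\R x_0$, the fibre over $p$ is homeomorphic to $[0,1)\times\R^{n-2}$, which has no compactly supported cohomology. If $\Phi(p)\in\R x_0$, the fibre is $E$ for $p\in C_0$ and is empty otherwise. Therefore
\[
H^{2n}_c(I)\cong H^{n+1}_c(C_0).
\]

Now project $I$ to $E$. Suppose the fibre over $\ell$ has nonzero $H^j_c$, and put $M=M_\ell$ and $k=\rk M$. At each point of $W^\circ$ we have $\dim MT_wW\geq k-\dim ML\geq k-\dim MY$. So the fibres of $M$ on $W^\circ$ have dimension at most $m-k+\dim MY$. By Lemmas~\ref{lem:sum} and~\ref{lem:multiplicative}, the function $\re(\ell\cdot y)$ on $Y^\circ$ satisfies
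\[
e(\re\,\ell\cdot y)\geq j-2m+k-\dim MY=d+(d-\dim MY)+(j-2n+k).
\]
By (2) and Lemma~\ref{lem:additive} with $\pi=M$, the vector $\ell$ lies in one of finitely many algebraic cones of dimension at most $2n-j$. These meet $E$ in a closed real algebraic set of dimension at most $2n-j-1$.

Thus the $j$th direct image with proper supports is supported on such a set, and its $H^{2n-j}_c$ vanishes. The Leray spectral sequence gives $H^{2n}_c(I)=0$, contradicting \eqref{eq:nonzero}.
\end{proof}

\section{Limits of equations}\label{sec:limits}

We describe $m$-dimensional cycles in $T_n$ by Chow forms of cycles in $\PP^n$ of a fixed degree, ignoring components that miss $T_n$. Together with zero, these forms make up a closed cone. When nonzero forms converge up to scalars, their cycles converge both as sets and as currents. Translating a cycle by $e^{-\xi}$ multiplies each coefficient $c_i$ of its Chow form by $e^{\alpha_i(\xi)}$, for an integral linear form $\alpha_i$.

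A \emph{family} $W(b)$ is given by a regular or holomorphic map $b\mapsto P(b)$ to this cone which is not identically zero. The cycle $W(b)$ is defined where $P(b)\neq0$, and an equation $w\in W(b)$ includes the condition $P(b)\neq0$. Families converge if their forms converge locally uniformly, after multiplication by constants.

For a facet $\sigma$, let $T_\sigma=\exp(\C\sigma)$. We recall that if $\xi$ is a general point of a facet $\sigma$ of $\Trop W$, then as $R\to\infty$ the cycles $e^{-R\xi}W$ converge to a nonempty union of translates of $T_\sigma$. This is the initial degeneration of $W$ \cite{MS15,KSZ92}. We need a version with slowly varying coefficients.

\begin{lemma}\label{lem:tentacle}
Let $W(b)$ be a family on an affine variety $B$, defined over a countable algebraically closed field $k_0$. Let $b_0$ be generic over $k_0$, let $\sigma$ be a facet of a component of $W(b_0)$, and let $\xi\in\sigma$. Suppose that $R_j\to\infty$ and that $b_j\in B$ satisfy
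\[
\log|h(b_j)|=o(R_j)\quad\text{for every nonzero }h\in k_0[B].
\]
Then there are real vectors $\xi_j=R_j\xi+o(R_j)$ such that every limit of the cycles $e^{-\xi_j}W(b_j)$ contains a translate $aT_\sigma$ with $\Log a=0$.
\end{lemma}

\begin{proof}
By a diagonal argument, we may assume that $\xi$ is a general point of $\sigma$. Among the terms of $P$ that are not identically zero, let $P_\xi$ be the sum of those with $\alpha_i(\xi)$ maximal. Then $P_\xi(b_0)$ is the Chow form of $\lim e^{-R\xi}W(b_0)$. So it is divisible by the Chow form of a translate $aT_\sigma$, where we can take $a$ algebraic over $k_0(b_0)$.

For large $j$, specialize $a$ to a point $a_j$ with the same property over $b_j$. The coordinates of $a$ and their inverses satisfy monic equations over $k_0(B)$, so $\Log a_j=o(R_j)$. Put $\xi_j=R_j\xi+\Log a_j$. After translation by $e^{-\xi_j}$, the $i$th nonzero coefficient has size $e^{R_j\alpha_i(\xi)+o(R_j)}$. Hence the terms outside $P_\xi$ disappear in the limit. What remains is divisible by the Chow form of $a_je^{-\Log a_j}T_\sigma$, and divisibility passes to limits.
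\end{proof}

For the rest of this section, fix an injective linear map $A\colon\C^d\to\C^n$ with image $L$. Let $\eta$ be the invariant $m$-form associated to $\C^n/L$, and let $\beta\geq0$ be a compactly supported continuous function on $\R^n$ with $\beta(0)>0$. We measure transversality by
\[
\nu(W)=\int_W\beta(\Log w)\,|\eta\wedge\bar\eta|.
\]
This function is continuous on the compact Chow variety, and is positive only if a component of $W$ is transverse to $L$. There are finitely many subtori of bounded degree. So there is a constant $c>0$ such that $\nu(W)\geq c$ whenever $W$ contains a translate $aT_\sigma$ with $\Log a=0$ and $L\oplus\C\sigma=\C^n$.

A \emph{polynomial family} is a family on $\C^d$ with polynomial coefficients. It is \emph{transverse} if $\nu(W(u))>0$ for some $u$. The next lemma says that in such a family, we can shift the difference between $\re Au$ and the position of the cycle in any direction we like, while keeping $\nu$ bounded below.

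\begin{lemma}\label{lem:move}
Let $W(u)$ be a transverse polynomial family, and let $x\in\R^n$. There are $v\in\C^d$ and real vectors $\theta_N=N(\re Av+x)+o(N)$ such that
\begin{enumerate}
\item each nonzero coefficient satisfies $c_i(Nv+u)/c_i(Nv)\to1$ for $u=o(N)$;
\item $\liminf_{N\to\infty}\nu\bigl(e^{-\theta_N}W(Nv+u)\bigr)\geq c$, uniformly for bounded $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k_0$ be a countable algebraically closed field of definition. By continuity of $\nu$, some member over a $k_0$-generic point has a component transverse to $L$. Apply Theorem~\ref{thm:real} to this component and $Y=L+x$. We obtain a $k_0$-generic $v$ such that $\re Av+x$ lies in a facet transverse to $L$. No nonzero homogeneous polynomial over $k_0$ vanishes at $v$. This gives (1), and shows that $\log|h(Nv)|=O(\log N)$ for every nonzero $h\in k_0[u]$. Lemma~\ref{lem:tentacle} now gives (2) for $u=0$, and the general case follows from (1).
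\end{proof}

Consider a sequence of families $W_j(u)$ on balls $|u|<r_j$, where $r_j\to\infty$. We call it \emph{tame} if the following holds along every subsequence, for all $u_j=o(r_j)$ and every coefficient $c_{j,i}$ that is not identically zero: after division by constants, the functions $c_{j,i}(u_j+u)$ have a subsequence converging locally uniformly to a nonzero polynomial. Then, for any real $\xi_j$, a subsequence of $e^{-\xi_j}W_j(u_j+u)$ converges to a polynomial family.

The next proof uses an almost minimal point, as in Ekeland's variational principle and the rescaling lemmas of Zalcman and Brody.

\begin{proposition}\label{prop:descent}
Let $W_j$ be tame, and let $\psi_j$ be holomorphic maps from the same balls to $\C^n$ with $d\psi_j\to A$ uniformly. Suppose there are real vectors $\xi_j^0$ with
\[
|\re\psi_j(0)-\xi_j^0|=o(r_j),
\]
such that $e^{-\xi_j^0}W_j$ converges to a transverse polynomial family. Then along a subsequence there are $u_j=o(r_j)$ and $\xi_j\in\R^n$ such that
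\[
e^{\psi_j(u_j+u)-\xi_j}\to ae^{Au},\qquad e^{-\xi_j}W_j(u_j+u)\to W(u),
\]
where $a\in T_n$ and $W(u)$ is a transverse polynomial family.
\end{proposition}

\begin{proof}
Call a pair $(u,\xi)$ with $|u|<r_j-1$ \emph{admissible} for $j$ if the average of $\nu(e^{-\xi}W_j(u+u'))$ over the unit ball of $u'$ is at least $c/2$. By bounded convergence, these averages pass to limits of families. Define the \emph{error} of the pair to be $|\re\psi_j(u)-\xi|$.

Apply Lemma~\ref{lem:move} to the given limit, and fix a large $N$. For large $j$, the pair $(Nv,\xi_j^0+\theta_N)$ is admissible, with error $E_j^0=o(r_j)$. Choose positive $\eps_j\to0$ such that $(E_j^0+1)/\eps_j=o(r_j)$. Among admissible pairs, choose $(u_j,\xi_j)$ so that
\begin{equation}\label{eq:potential}
|\re\psi_j(u)-\xi|+\eps_j|u|
\end{equation}
is within $1$ of its infimum. Then $u_j=o(r_j)$. Along a subsequence, $e^{-\xi_j}W_j(u_j+u)$ converges to a polynomial family $W(u)$, which is transverse by admissibility. It remains to show that the errors $E_j$ of these pairs are bounded, since then a further subsequence gives $a$.

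Suppose that $E_j\to\infty$ along a subsequence. We may assume that $(\re\psi_j(u_j)-\xi_j)/E_j$ tends to a unit vector $x$. Apply Lemma~\ref{lem:move} to $W(u)$ and $x$, obtaining new $v$ and $\theta_N$. Fix $N>4$ so large that the average of $\nu(e^{-\theta_N}W(Nv+u'))$ exceeds $c/2$ and
\[
|\theta_N-N(\re Av+x)|<N/4.
\]
For large $j$, the pair $(u_j+Nv,\xi_j+\theta_N)$ is admissible. Its error vector differs from the old one by $N\re Av-\theta_N+o(1)$, which is within $N/4+o(1)$ of $-Nx$. So its error is at most $E_j-3N/4+o(1)$, while the second term of \eqref{eq:potential} has changed by $o(1)$. This contradicts the choice of $(u_j,\xi_j)$.
\end{proof}

To return from a limit, we use a standard form of Hurwitz's theorem.

\begin{lemma}\label{lem:hurwitz}
Suppose that holomorphic maps $\phi_j\to\phi$ to $T_n$ and families $W_j\to W$ converge near $u_0\in\C^d$. If $u_0$ is an isolated solution of $\phi(u)\in W(u)$, then for large $j$ the equation $\phi_j(u)\in W_j(u)$ has an isolated solution near $u_0$.
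\end{lemma}

\begin{proof}
Near $u_0$, the sets $X_j=\{(u,w):w\in W_j(u)\}$ are analytic of pure dimension $n$, and they converge to the corresponding set $X$. Choose a small ball $U$ about $(u_0,\phi(u_0))$ such that $w\neq\phi(u)$ on $X\cap\partial U$. There is a ball $\Omega$ about $1\in T_n$ such that, for large $j$, the map $w/\phi_j(u)$ on $X_j\cap U$ is proper over $\Omega$ and takes some value in $\Omega$. Its fibres over $\Omega$ are compact analytic sets, hence finite. By dimension, its image contains $\Omega$.
\end{proof}

\begin{proposition}\label{prop:polynomial}
Suppose $L$ lies in no proper rational subspace. For every transverse polynomial family $W(u)$ and every $a\in T_n$, the equation $ae^{Au}\in W(u)$ has an isolated solution.
\end{proposition}

\begin{proof}
First suppose the family is constant, and let $W'$ be a component of $a^{-1}W$ transverse to $L$. Then $L\times W'$ is rotund by Lemma~\ref{lem:transverse}. The main theorem of \cite{Gal23} states that every additively free rotund product of a linear space with a subvariety of the torus contains a point $(z,e^z)$. Adjoining a coordinate as in Proposition~\ref{prop:one}, we can take $e^z$ to be a smooth point of $W'$, lying on no other component, at which $L\oplus T_{e^z}W'=\C^n$. Such a solution is isolated.

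In general, apply Lemma~\ref{lem:move} with $x=0$, and put
\[
\psi_N(u)=\log a+A(Nv+u),\qquad W_N(u)=W(Nv+u).
\]
We have $|\re\psi_N(0)-\theta_N|=o(N)$. Choose $r_N\to\infty$ with $r_N=o(N)$ such that this error is $o(r_N)$. By part (1) of the lemma, the sequence $W_N$ is tame and all of its limit families are constant. By part (2), a subsequence satisfies the hypotheses of Proposition~\ref{prop:descent} with $\xi_N^0=\theta_N$. The resulting limit equation has an isolated solution by the constant case, and Lemma~\ref{lem:hurwitz} finishes the proof.
\end{proof}

\section{Completing the proof}

Let $V$ be as in Theorem~\ref{thm:main}, and let $Y$ satisfy \eqref{eq:rotund}. By Proposition~\ref{prop:one}, we need only one solution. After a change of coordinates in $\GL_n(\Z)$, we can write $z=(z',z'')\in\C^{n'}\times\C^k$, where $z''$ vanishes on $Y$ and no nonzero rational linear form in $z'$ does. We regard $Y$ as a subvariety of $\C^{n'}$. The coordinates $z''$ will grow more slowly than $z'$, and we will treat their exponentials as coefficients.

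For very general $y\in Y$, we have $\dim MT_yY=\dim MY$ for all $M$. In particular, $T_yY$ lies in no proper rational subspace of $\C^{n'}$. The components of a very general fibre $V_z$ are conjugate, so each satisfies \eqref{eq:rotund}. By Lemma~\ref{lem:transverse}, they are transverse to $T_yY$. Since $T_yY\subseteq\C^{n'}$, they dominate $T_k$, and $T_yY$ is transverse to a component of a general fibre over $T_k$.

It follows that $V$ dominates $B=Z\times T_k$, with general fibres of dimension $n'-d$ in $T_{n'}$. Clearing denominators in their Chow form gives a family $W(b)$ on $B$. Because $V$ is closed, $W(b)$ lies in the fibre of $V$ over $b$ wherever it is defined. So it suffices to solve
\begin{equation}\label{eq:goal}
e^{z'}\in W(z,e^{z''}),\qquad z\in Z.
\end{equation}
Let $k_0$ be a countable algebraically closed field over which $V$, $Y$ and this family are defined. We have seen that some member $W(b_0)$, with $b_0$ generic over $k_0$, has a component transverse to a general tangent space of $Y$. By Theorem~\ref{thm:real}, there is a very general $y_0\in Y$ such that $\re y_0$ lies in a facet $\sigma$ of this component, and $\sigma$ is transverse to $L=T_{y_0}Y$.

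We next parametrize $Z$ in the direction of $y_0$. Consider the closure of $\{(\lambda z,\lambda):z\in Z,\ \lambda\neq0\}$, whose fibre over $\lambda=0$ is $Z_\infty$. Normalize it, and choose a divisor lying over $Y$. Since $y_0$ is very general, at a point over $y_0$ the total space and the divisor are smooth, and the divisor is \'etale over $Y$. Choose $d$ coordinates $z_I$ that are local coordinates on $Y$ at $y_0$. We obtain local coordinates $(\zeta,s)$ and a holomorphic map $\psi(\zeta,s)$ to $\C^n$ such that
\[
\lambda=s^p,\qquad \psi_I=y_{0,I}+\zeta,\qquad s^{-p}\psi(\zeta,s)\in Z\quad(s\neq0)
\]
for some integer $p\geq1$, and $\psi(\zeta,0)$ parametrizes $Y$ near $y_0$. Again because $y_0$ is very general, every nonzero element of $k_0(Z)$ is a power of $s$ times a unit in these coordinates.

For large integers $j$, set
\[
R_j=j^p,\qquad z_j(u)=R_j\,\psi(u/R_j,1/j),\qquad b_j(u)=\bigl(z_j(u),e^{z_j''(u)}\bigr).
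\]
Let $A$ be the derivative of $\psi'(\zeta,0)$ at $\zeta=0$, so that $A$ has image $L$. For $u=o(R_j)$, we have
\[
dz_j'\to A,\qquad z_j''=O(R_j/j),\qquad dz_j''=O(1/j),
\]
and each nonzero $f\in k_0(Z)$ satisfies $j^{-C}\leq|f(z_j(u))|\leq j^C$ for some $C=C(f)$. The derivatives $\partial/\partial u_i$ are the rational vector fields on $Z$ dual to $dz_I$. The classical Wronskian argument now controls the coefficients.

\begin{lemma}\label{lem:coefficients}
Let $h\in k_0[B]$ be nonzero, and let $u_j=o(R_j)$. There are constants $\kappa_j>0$ with $\log\kappa_j=o(R_j)$ such that every subsequence of $h(b_j(u_j+u))/\kappa_j$ has a further subsequence converging locally uniformly to a nonzero polynomial.
\end{lemma}

\begin{proof}
Write $h(z,e^{z''})=\sum_q f_q$, where $f_q=a_q(z)e^{q\cdot z''}$, the integer vectors $q$ are distinct, and the $a_q\in k_0[Z]$ are nonzero. Since $Z$ is additively free, Ax's theorem \cite{Ax71} shows that the functions $e^{z_i}$ are algebraically independent over $\C(Z)$. So the $f_q$ are linearly independent, and there are multi-indices $\gamma_i$ for which $\det(\partial^{\gamma_i}f_q)$ is not identically zero. We have
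\[
\partial^{\gamma_i}f_q=a_{iq}\,e^{q\cdot z''},\qquad a_{iq}\in k_0(Z),\qquad\det(a_{iq})\neq0.
\]
Put $\mu_j=\max_q|e^{q\cdot z_j''(u_j)}|$, and let $h_j(u)=h(b_j(u_j+u))$. By Cramer's rule, for a sufficiently large integer $C$, some Taylor coefficient of $h_j$ of order at most $4C$ has size at least $j^{-C}\mu_j$.

On the polydisc of radius $\sqrt j$, the function $z_j''(u_j+u)$ varies by $o(1)$. Enlarging $C$, we get $|h_j|\leq j^C\mu_j$ there. By Cauchy's estimates, the terms of order greater than $4C$ sum to $O(j^{-C-1/2}\mu_j)$ on bounded sets. We can therefore take $\kappa_j$ to be the largest absolute value of a coefficient of order at most $4C$. Finally, $\log\kappa_j=O(R_j/j+\log j)=o(R_j)$.
\end{proof}

Apply Lemma~\ref{lem:coefficients} with $u_j=0$, and pass to a subsequence along which the limit exists for all of the countably many $h$. Choose $u^*\in\C^d$ at which none of the limit polynomials vanishes. Then the points $b_j(u^*)$ satisfy the hypothesis of Lemma~\ref{lem:tentacle}. That lemma gives real vectors
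\[
\xi_j^0=R_j\re y_0+o(R_j)=\re z_j'(0)+o(R_j)
\]
such that every limit of $e^{-\xi_j^0}W(b_j(u^*))$ has $\nu\geq c$.

Choose $r_j\to\infty$ with $r_j=o(R_j)$ and $|\re z_j'(0)-\xi_j^0|=o(r_j)$. By Lemma~\ref{lem:coefficients}, the families $W_j(u)=W(b_j(u))$ on $|u|<r_j$ are tame. Along a subsequence, $e^{-\xi_j^0}W_j$ converges to a polynomial family. By the choice of $u^*$, this family is defined at $u^*$, so it is transverse.

We can now apply Proposition~\ref{prop:descent}, in dimension $n'$, with $\psi_j=z_j'$. After translation, the equations
\[
e^{z_j'(u)}\in W(b_j(u))
\]
converge to an equation $ae^{Au}\in W_\infty(u)$, where $W_\infty$ is a transverse polynomial family. Since $L$ lies in no proper rational subspace, Proposition~\ref{prop:polynomial} gives an isolated solution of the limit. By Lemma~\ref{lem:hurwitz}, the $j$th equation has a solution for infinitely many $j$. Each such solution satisfies \eqref{eq:goal}, and Theorem~\ref{thm:main} follows. \qed

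\end{document}
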